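\documentclass[reqno,11pt]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[margin=1.1in]{geometry}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{notation}[theorem]{Notation}
\newtheorem{remark}[theorem]{Remark}
\newtheorem{example}[theorem]{Example}

\newcommand{\kk}{\Bbbk}
\newcommand{\ZZ}{\mathbb{Z}}
\newcommand{\NN}{\mathbb{N}}
\newcommand{\CC}{\mathbb{C}}
\newcommand{\FF}{\mathbb{F}}
\newcommand{\la}{\lambda}
\newcommand{\La}{\Lambda}
\newcommand{\De}{\Delta}
\newcommand{\al}{\alpha}
\newcommand{\be}{\beta}
\newcommand{\ze}{\zeta}
\newcommand{\fn}{\mathfrak{n}}
\DeclareMathOperator{\wt}{wt}
\DeclareMathOperator{\Tr}{Tr}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\CT}{CT}
\DeclareMathOperator{\Nest}{Nest}
\DeclareMathOperator{\Flag}{Flag}
\DeclareMathOperator{\Hom}{Hom}

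\title{The Oblomkov--Rasmussen--Shende conjecture for torus links}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
Oblomkov, Rasmussen and Shende conjectured that the triply graded homology of the link of a plane curve singularity is given by the weight polynomials of its nested Hilbert schemes. We prove this, in all three gradings, for the curves $y^n=x^d$ with $n$ and $d$ arbitrary, that is, for all positive torus links. We also prove the Hilb-vs-Quot conjecture of Kivinen and Trinh, with its parabolic refinement, for every Newton nondegenerate germ containing neither coordinate axis. Submodules are counted by running a first-in first-out list, and the counts are compared through two traces on the affine Hecke algebra.
\end{abstract}

\maketitle

\section{Introduction}

A germ of a complex plane curve meets a small sphere in a \emph{link}. A basic problem about such germs is to recover the invariants of the link from the local ring $R$ of the curve. Oblomkov and Shende~\cite{OS} conjectured, and Maulik~\cite{Mau} proved, that the HOMFLY polynomial is a generating function for Euler characteristics of spaces of ideals of $R$. In 2012, Oblomkov, Rasmussen and Shende~\cite{ORS} conjectured that weight polynomials give, in the same way, the Poincar\'e series of the triply graded Khovanov--Rozansky homology. We call this the \emph{ORS conjecture}.

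Its main test case is the curve $y^n=x^d$, whose link is the torus link $T(n,d)$. The homology of these links was computed in~\cite{EH,Me,HM}. For coprime $n$ and $d$, the weight polynomials were computed in~\cite{ORS}, but the two answers have very different forms. In that case the lowest $a$-degree can be reached through rational Cherednik algebras~\cite{GORS,OY,Ma}.

In~\cite{KT}, Kivinen and Trinh replaced the ideals of $R$ by the $R$-submodules of its normalization $S$. Extending a conjecture of Cherednik~\cite{Ch}, they predicted that this only changes the variables of the generating function. They matched the submodules of $S$ with the homology of $T(n,d)$ when $n$ divides $d$ or is coprime to it. They proved their \emph{Hilb-vs-Quot conjecture}, and with it the ORS conjecture, for $n=3$ and $3\nmid d$.

In this paper, we prove the ORS conjecture for all $n$ and $d$. We know of no earlier proof for all torus knots in all $a$-degrees, nor for all torus links in any $a$-degree. We prove the Hilb-vs-Quot conjecture for the following larger family.

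\begin{definition}\label{def:germ}
Let $\kk$ be a field. For $1\le j\le g$, let $n_j,d_j$ be coprime positive integers and let $y_j=b_j\varpi_j^{d_j}+\cdots\in\kk[[\varpi_j]]$ with $b_j\neq0$. Assume that $b_i^{n_i}\ne b_j^{n_j}$ whenever $i\neq j$ and the \emph{slopes} $d_i/n_i$ and $d_j/n_j$ are equal. Put
$$S=\prod_{j=1}^g\kk[[\varpi_j]],\qquad x=(\varpi_j^{n_j})_j,\qquad y=(y_j)_j,\qquad n=\sum_j n_j,\qquad d=\sum_j d_j.$$
We call the subring $R=\kk[[x,y]]$ of $S$ a \emph{nondegenerate germ}.
\end{definition}

Over $\CC$, these are the Newton nondegenerate germs containing neither axis. For $y^n=x^d$ we have $g=\gcd(n,d)$, and all slopes equal $d/n$.

\begin{notation}
Let $\kk=\CC$, let $A\in\{R,S\}$, and let $\nu=(\nu_1,\ldots,\nu_k)$ be a composition of $d$. Consider the following projective varieties of chains of $R$-modules:
\begin{align*}
\Nest^{l,r}_A&=\{A\supseteq\La\supseteq\La'\supseteq x\La+y\La \mid \dim A/\La=l,\ \dim\La/\La'=r\},\\
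\Flag^{l,\nu}_A&=\{A\supseteq\La_0\supseteq\cdots\supseteq\La_k=y\La_0\mid \dim A/\La_0=l,\ \dim\La_{i-1}/\La_i=\nu_i\}.
\end{align*}
Write $[X]$ for the weight polynomial of $X$, normalized by $[\mathbb{A}^1]=Q$, and set
$$\mathcal N_A(s,Q,a)=\sum_{l,r\geq0}s^la^rQ^{\binom r2}[\Nest_A^{l,r}],\qquad \mathcal F_{A,\nu}(s,Q)=\sum_{l\geq 0}s^l[\Flag_A^{l,\nu}].$$
\end{notation}

We show in Theorem~\ref{thm:HQ} that every nondegenerate germ satisfies
\begin{equation}\label{eq:HQ}
\mathcal N_R(s,Q,a)=\mathcal N_S(s,sQ,a)\qquad\text{and}\qquad \mathcal F_{R,\nu}(s,Q)=\mathcal F_{S,\nu}(s,sQ).
\end{equation}
The case $\nu=(d)$ is the Hilb-vs-Quot conjecture. General $\nu$ gives its parabolic refinement, up to exchanging $x$ and $y$. The ORS conjecture states that $\mathcal N_R(\mathsf q^2,\mathsf t^2,\mathsf a^2\mathsf t)$ is the Poincar\'e series of the unreduced homology of the link, up to a normalizing monomial. Let $\mathcal P_{n,d}(q,t,a)$ be this series for $T(n,d)$, with the gradings and normalization of~\cite{HM}. The conjecture for $y^n=x^d$, proved in Theorem~\ref{thm:ORS}, then reads
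\begin{equation}\label{eq:ORS}
\mathcal N_R(s,Q,a)=\mathcal P_{n,d}\big(s,(sQ)^{-1},a\big).
\end{equation}

Our way of counting resembles the right inverse of the Pak-Stanley labeling constructed by Bernardi and Goregaokar~\cite{BG}. Their algorithm reads a configuration in time order. An index enters a first-in first-out list, stays there for a fixed duration, and meanwhile charges the indices that are still waiting. We run such a list on the generators of a module. The charges count its free parameters, and the length of the list governs the $a$-grading. Submodules of $S$ correspond to runs starting at time $0$, while ideals of $R$ turn out to be counted by runs on the whole time axis. For coprime $n$ and $d$, the cells involved go back to Piontkowski~\cite{Pi}, and their relation to the Pak-Stanley labeling is due to Gorsky, Mazin and Vazirani~\cite{GMV1}. The main new step is the comparison of the one-sided and two-sided counts.

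The paper is organized as follows. Section~\ref{sec:bg} collects the results that we quote. In Section~\ref{sec:list}, we count submodules of $S$ and match them with link homology. In Section~\ref{sec:ideals}, we turn the count of ideals into a trace. In Section~\ref{sec:traces}, we evaluate the one-sided and two-sided traces. In Section~\ref{sec:main}, we deduce~\eqref{eq:HQ} and~\eqref{eq:ORS}.

\section{Background and notation}\label{sec:bg}

We write $\NN=\{0,1,2,\ldots\}$. For $\la\in\ZZ^n$, we put $\la^+=\sum_i\max(\la_i,0)$ and $\la^-=\sum_i\max(-\la_i,0)$. Until Section~\ref{sec:main}, $R$ is a nondegenerate germ over a finite field $\kk=\FF_Q$, and $v=1/Q$.

\subsection{Torus link homology}
For pairs of binary words with equally many ones, define $p(\cdot,\cdot)\in\ZZ[a,t^{\pm1}][[q]]$ by $p(\emptyset,0^k)=p(0^k,\emptyset)=\big(\frac{1+a}{1-q}\big)^k$ and
\begin{equation}\label{eq:HM}
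\begin{aligned}
p(\al1,\be1)&=(t^l+a)\,p(\al,\be), & p(\al0,\be1)&=p(\al,1\be),\\
p(\al0,\be0)&=t^{-l}p(1\al,1\be)+qt^{-l}p(0\al,0\be),\quad & p(\al1,\be0)&=p(1\al,\be),
\end{aligned}
\end{equation}
where $l$ is the number of ones in $\be$.

\begin{theorem}[Hogancamp and Mellit~\cite{HM}]\label{thm:HM}
For all $n,d\geq1$, one has $\mathcal P_{n,d}=p(0^n,0^d)$.
\end{theorem}

\subsection{Lattices}
Let $V=\bigoplus_jV_j$ with $V_j=\kk((\varpi_j))$. This is a vector space of dimension $n$ over $\kk((x))$. Fix a small $\varepsilon>0$ and give the monomial $\varpi_j^i\in V_j$ the \emph{position} $i/n_j+j\varepsilon$. List the monomials by increasing position as $(\xi_k)_{k\in\ZZ}$, so that $S$ is spanned by those with $k\geq0$. (Spans are always closed.) Then $x\xi_k=\xi_{k+n}$. Let $y_0=(b_j\varpi_j^{d_j})_j$, and let $w$ be the affine permutation defined by $y_0\xi_k\in\kk^\times\xi_{w(k)}$.

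A \emph{lattice} is a $\kk[[x]]$-submodule $\La\subset V$ with $x^NS\subseteq\La\subseteq x^{-N}S$ for some $N$. Let $\De(\La)$ be the set of $k$ such that $\La$ contains a vector $\xi_k+(\text{later monomials})$. There is a unique $\la\in\ZZ^n$ with
$$\De(\La)=\bigsqcup_{i=1}^n\,(i-1+n\la_i+n\NN).$$
We use $\la$ and $\De$ interchangeably as indices. The lattices with a given $\la$ form a finite \emph{cell} $C_\la$, and for $\La\in C_\la$ we have
$$\dim S/(\La\cap S)=|\NN\setminus\De|=\la^+,\qquad \dim(\La+S)/S=|\De\setminus\NN|=\la^-.$$
Let $U$ be the group of $\kk((x))$-linear maps sending each $\xi_k$ to $\xi_k+(\text{later monomials})$. Then $y\in y_0U$, and $C_\De$ is the $U$-orbit of the lattice $\La_\De$ spanned by the $\xi_k$ with $k\in\De$. The Iwahori subgroup $I$ is generated by $U$ and the constant diagonal matrices. Integrals over $U$ and its subgroups use Haar probability measure.

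\subsection{Hecke operators}\label{sec:hecke}
The facts in this subsection are standard; see~\cite{HKP} and~\cite[Chapter V]{Mac}. Let $[\la]$ be the indicator function of $C_\la$. The affine Hecke algebra acts on the span of these functions by convolution: $T_w$ is convolution with $IwI$, which has volume $Q^{\ell(w)}$, where $\ell$ is the length. The algebra is generated by $T_1,\ldots,T_{n-1}$ and $\pi^{\pm1}$. If $s_i$ exchanges the coordinates $i$ and $i+1$, then
\begin{equation}\label{eq:action}
\pi[\la]=[\la_n+1,\la_1,\ldots,\la_{n-1}],\qquad
T_i[\la]=\begin{cases}[s_i\la]&\text{if }\la_i>\la_{i+1},\\ Q[\la]&\text{if }\la_i=\la_{i+1},\\ Q[s_i\la]+(Q-1)[\la]&\text{if }\la_i<\la_{i+1}.\end{cases}
\end{equation}
The elements $\sigma_i=Q^{-1/2}T_i$ and $\pi$ satisfy the relations of the braid group of the annulus, as well as $\sigma_i-\sigma_i^{-1}=\kappa$, where $\kappa=Q^{1/2}(1-v)$. Put
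$$Y_i=\sigma_{i-1}^{-1}\cdots\sigma_1^{-1}\,\pi\,\sigma_{n-1}\cdots\sigma_i,\qquad z_i=Q^{(n-1)/2}\,Y_i.$$

The $z_i$ commute, and their symmetric polynomials are central. The map $f\mapsto f(z)[0]$ identifies the Laurent polynomials in $z_1,\ldots,z_n$ with the span of the $[\la]$. Under this identification,
\begin{equation}\label{eq:DL}
vT_i=1+(z_{i+1}-vz_i)\,\partial_i,\qquad\text{where }\ \partial_if=\frac{f-s_if}{z_i-z_{i+1}}.
\end{equation}
Moreover, $[\la]$ is a nonzero multiple of the polynomial $E_\la$ given by $E_\la=z^\la$ for weakly decreasing $\la$, and $E_{s_i\la}=vT_iE_\la$ for $\la_i>\la_{i+1}$. For an indeterminate $v$, the $E_\la$ are unitriangular in the monomials and form a $\ZZ[v]$-basis of $\ZZ[v][z^{\pm1}]$. We write $\langle f\rangle_\la$ for the coefficient of $E_\la$ in $fE_\la$.

By the Satake isomorphism, a symmetric polynomial $F(z)$ acts on functions $\chi$ on lattices by
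$$(F\chi)(\La')=\sum_{\La\supseteq\La'}\varphi_F(\La,\La')\chi(\La),$$
where $\varphi_F$ is $GL(V)$-invariant. For the complete symmetric polynomial $h_r$, this kernel is $1$ if $\dim\La/\La'=r$. For the elementary symmetric polynomial $e_r$, it is $Q^{\binom r2}$ if $\dim\La/\La'=r$ and $x\La\subseteq\La'$. Both kernels vanish otherwise.

\begin{notation}
From now on, $F$ is either $h_{\nu_1}\cdots h_{\nu_k}$ or $F_a=\sum_{r=0}^da^re_rh_{d-r}$. For $A\in\{R,S\}$, we set
$$c_\la(F)=\sum_{\La\in C_\la}\varphi_F(\La,y\La),\qquad Z_{A,F}(s)=\sum_{\La\subseteq A}s^{\dim A/\La}\varphi_F(\La,y\La).$$
\end{notation}

Only lattices with $y\La\subseteq\La$ contribute, and every lattice between $y\La$ and $\La$ is then an $R$-module. Thus $Z_{A,F}$ is the series $\mathcal F_{A,\nu}$ or $\mathcal N_A$, with weight polynomials replaced by numbers of $\FF_Q$-points. By the $Q$-binomial theorem, if $\La'\subseteq\La$ has codimension $d$ then
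\begin{equation}\label{eq:phia}
\varphi_{F_a}(\La,\La')=\prod_{0\le i<m}(1+aQ^i),\qquad m=\dim\La/(x\La+\La').
\end{equation}

\section{Counting submodules with a first-in first-out list}\label{sec:list}

In this section, we first show that $y$ can be replaced by a random operator. We then use the list to prove the following result.

\begin{theorem}\label{thm:quot}
If all slopes are equal, then $Z_{S,F_a}(q)=\mathcal P_{n,d}(q,1/Q,a)$.
\end{theorem}

The first lemma allows arbitrary slopes. Its proof is a version of the successive approximation argument of Goresky, Kottwitz and MacPherson~\cite{GKM}.

\begin{lemma}\label{lem:average}
For all $\la\in\ZZ^n$, one has
$$c_\la(F)=\sum_{\La\in C_\la}\int_U\varphi_F(\La,yu\La)\,du.$$
This number is the coefficient of $[\la]$ in $Q^{-\ell(w)}T_{w^{-1}}F(z)[\la]$.
\end{lemma}

\begin{proof}
Let $U'=U\cap yUy^{-1}$, and let $U_\La$ be the stabilizer of $\La$ in $U$. Since $U'$ permutes $C_\la$ and $\varphi_F$ is invariant,
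$$c_\la(F)=\sum_{\La\in C_\la}\int_{U'\times U_\La}\varphi_F\big(\La,y\,\Theta(h,h')\La\big)\,dh\,dh',\qquad \Theta(h,h')=(y^{-1}hy)^{-1}hh'.$$
So the first claim follows once we show that $\Theta$ is uniformly distributed in $U$.

An \emph{elementary map} is a $\kk((x))$-linear map sending some $\xi_k$ to some $\xi_{k'}$, and killing $\xi_m$ for $m\not\equiv k \pmod n$. Its \emph{degree} is the position of $\xi_{k'}$ minus that of $\xi_k$. The degrees form a discrete set. Let $\fn_r$ and $\fn_{>r}$ be the spans of the elementary maps of degree $\geq r$ and $>r$. Then $U=1+\fn_{>0}$, and for $r>0$ the group $(1+\fn_r)/(1+\fn_{>r})$ is central in $U/(1+\fn_{>r})$.

Let $\al\in\fn_r\cap y\fn_ry^{-1}$, and let $\be\in\fn_r$ preserve $\La$. Replacing $(h,h')$ by $(h(1+\al),h'(1+\be))$ preserves the measure. Modulo $1+\fn_{>r}$, it multiplies $\Theta$ by $1+\al-y_0^{-1}\al y_0+\be$. By induction on $r$, it suffices to show that the elements $\al-y_0^{-1}\al y_0+\be$ span $\fn_r/\fn_{>r}$. We check this in each block $\Hom(V_i,V_j)$, on which the conjugation $\al\mapsto y_0^{-1}\al y_0$ adds $d_i/n_i-d_j/n_j$ to the degree.

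\smallskip
\noindent\textbf{Case 1}: The two slopes differ. Let $\al'$ have degree $r$. If conjugation raises the degree, take $\al=\al'$. Otherwise take $\al=-y_0\al'y_0^{-1}$. With $\be=0$, either choice gives $\al'$ modulo $\fn_{>r}$.

\smallskip
\noindent\textbf{Case 2}: The slopes agree and $i\ne j$. The $n_i$-th power of the conjugation is the scalar $(b_i/b_j)^{n_i}\neq1$. Hence $\al\mapsto\al-y_0^{-1}\al y_0$ is invertible in degree $r$.

\smallskip
\noindent\textbf{Case 3}: $i=j$. If the block is nonzero in degree $r$, it has as a basis the $n_j$ elementary maps $\varpi_j^c\mapsto\varpi_j^{c+n_jr}$, with $c$ taken modulo $n_j$. Conjugation permutes them in a single cycle, since $\gcd(n_j,d_j)=1$. So the terms $\al-y_0^{-1}\al y_0$ give all combinations whose coefficients sum to zero, and we need just one basis element in addition. Take $c$ maximal with $\varpi_j^c\in\La_\De\setminus x\La_\De$. All higher powers of $\varpi_j$ lie in $\La_\De$, so the corresponding elementary map $\be_0$ preserves $\La_\De$. Write $\La=u\La_\De$ with $u\in U$. Then $\be=u\be_0u^{-1}$ preserves $\La$ and equals $\be_0$ modulo $\fn_{>r}$.

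\smallskip
This proves the first claim. For every $\La\in C_\la$, the lattice $u\La$ is uniform in $C_\la$, so we may replace it by $u\La_\De$. Since $y\in IwI$, we get
$$c_\la(F)=\int_U(F[\la])(yu\La_\De)\,du=Q^{-\ell(w)}\big(T_{w^{-1}}F[\la]\big)(\La_\De),$$
which is the second claim.
\end{proof}

For the rest of this section all slopes are equal, so that $w(k)=k+d$. Since $\De(y\La)=\De(\La)+d$, we have $c_\De(F)=0$ unless $\De+d\subseteq\De$. We call such a set $\De$ \emph{invariant}.

\begin{definition}
Let $\De$ be invariant, and let $G=\De\setminus(\De+n)$ be its set of \emph{generators}. We read the integers in increasing order and keep a list, which is initially empty. At time $\tau$, we remove $\tau-d$ from the front of the list if $\tau-d\in G$, and we append $\tau$ if $\tau\in G$. Just before time $\tau$, the list is
$$O_\tau=\{i\in G\mid \tau-d\le i<\tau\}.$$
The time $\tau$ is a \emph{rise} if $|O_{\tau+1}|>|O_\tau|$, and a \emph{fall} if $|O_{\tau+1}|<|O_\tau|$. We set
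$$\wt(\De)=\prod_{\tau\notin\De}Q^{|O_\tau|}\prod_{\tau\text{ rise}}\big(1+aQ^{|O_\tau|}\big).$$
\end{definition}

If $\tau\notin\De$, the class of $\tau$ modulo $n$ is still waiting for its generator. It is charged once by each member of the list, as in the algorithm of~\cite{BG}.

\begin{lemma}\label{lem:wt}
For every invariant set $\De$, one has $c_\De(F_a)=\wt(\De)$.
\end{lemma}

\begin{proof}
Here $y$ normalizes $U$, so $yU$ is stable under conjugation by $U$. By Lemma~\ref{lem:average}, $c_\De(F_a)$ is $|C_\De|$ times the expectation of $\varphi_{F_a}(\La_\De,\gamma\La_\De)$ for a uniform $\gamma\in yU$. For $i\in G$, we have
$$\gamma\xi_i=y_0\xi_i+\sum_{\tau>i+d}\gamma_{i,\tau}\xi_\tau,$$
and the coefficients $\gamma_{i,\tau}\in\FF_Q$ are independent and uniform.

Each lattice in $C_\De$ has a unique basis of the form $\xi_i+\sum_{\tau>i,\,\tau\notin\De}c_{i,\tau}\xi_\tau$ with $i\in G$. So $\log_Q|C_\De|$ is the number of pairs $i<\tau$ with $i\in G$ and $\tau\notin\De$. We have $\gamma\La_\De\subseteq\La_\De$ exactly when $\gamma_{i,\tau}=0$ for all such pairs with $\tau>i+d$. The other pairs are those with $i\in O_\tau$. Hence $|C_\De|$ times the probability of this inclusion is the first product in $\wt(\De)$.

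We now condition on the inclusion and work in $\La_\De/x\La_\De$, which has the basis $(\xi_j)_{j\in G}$. Let $W_\tau$ be the span of the $\xi_j$ with $j\geq\tau$, modulo the images of the $\gamma\xi_i$ with $i\in G$ and $i+d\geq\tau$. Let $B_\tau(a)$ be the expectation of
$$\prod_{0\le i<\dim W_\tau}(1+aQ^i)=\sum_ra^rQ^{\binom r2}\,\#\{\text{subspaces of codimension $r$ in }W_\tau\}.$$
For $\tau\gg0$ we have $B_\tau=1$. For $\tau\ll0$, by~\eqref{eq:phia}, $B_\tau$ is the conditional expectation that we want.

If $\tau$ is a rise, then $\dim W_\tau=\dim W_{\tau+1}+1$, so $B_\tau(a)=(1+a)B_{\tau+1}(Qa)$. If $\tau$ is a fall, then $W_\tau$ is the quotient of $W_{\tau+1}$ by a new uniform vector. A subspace of codimension $r$ contains this vector with probability $Q^{-r}$, so $B_\tau(a)=B_{\tau+1}(a/Q)$. At all other times $W_\tau\cong W_{\tau+1}$, because either nothing is added or the new relation eliminates $\xi_\tau$. Therefore, in passing from $\tau+1$ to $\tau$, the quantity $B_\tau(aQ^{|O_\tau|})$ is multiplied by $1+aQ^{|O_\tau|}$ at a rise, and is unchanged otherwise. This gives the second product.
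\end{proof}

We now read the recursion~\eqref{eq:HM} along an invariant set, as in~\cite{GMV2}.

\begin{proof}[Proof of Theorem~\ref{thm:quot}]
Put $t=1/Q$. By Lemma~\ref{lem:wt}, $Z_{S,F_a}(q)$ is the sum of $q^{|\NN\setminus\De|}\wt(\De)$ over the invariant sets $\De\subseteq\NN$. We attach two words to each time $\tau$. The word $\al_\tau$ lists the values $\mathbf 1_\De(k)$ for $k=\tau-1,\ldots,\tau-n$, omitting those $k$ with $k-d\in\De$. The word $\be_\tau$ lists them for $k=\tau-1,\ldots,\tau-d$, omitting those $k$ with $k-n\in\De$. Then $(\al_0,\be_0)=(0^n,0^d)$, both words are eventually empty, and $\be_\tau$ contains $|O_\tau|$ ones.

If $\tau-n-d\in\De$, then $\tau\in\De$ and the words do not change at time $\tau$. Otherwise their last letters are $\mathbf 1_\De(\tau-n)$ and $\mathbf 1_\De(\tau-d)$. The possible steps are listed below, with their factors in~\eqref{eq:HM}.
$$\begin{array}{c|l|c|c}
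(\al_\tau,\be_\tau)&\text{time }\tau&(\al_{\tau+1},\be_{\tau+1})&\text{factor}\\ \hline
(\al1,\be1)&\tau\in\De,\text{ a fall}&(\al,\be)&t^{|O_{\tau+1}|}+a\\
(\al0,\be1)&\tau\in\De&(\al,1\be)&1\\
(\al1,\be0)&\tau\in\De&(1\al,\be)&1\\
(\al0,\be0)&\tau\in\De,\text{ a rise}&(1\al,1\be)&t^{-|O_\tau|}\\
(\al0,\be0)&\tau\notin\De&(0\al,0\be)&qt^{-|O_\tau|}
\end{array}$$
Each of the first four steps either shortens the words, or keeps their lengths and lowers the number of zeros. So the expansion of $p(0^n,0^d)$ by~\eqref{eq:HM} terminates modulo any power of $q$, and its terms correspond to the invariant sets $\De\subseteq\NN$.

The list starts and ends empty, so the rises from length $l$ to $l+1$ can be paired with the falls from $l+1$ to $l$. Each pair contributes $t^{-l}(t^l+a)=1+aQ^l$. Hence the term of $\De$ is $q^{|\NN\setminus\De|}\wt(\De)$, and Theorem~\ref{thm:HM} concludes the proof.
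\end{proof}

\section{Counting ideals with a two-sided trace}\label{sec:ideals}

In this section the slopes are again arbitrary. The series $Z_{S,F}(s)$ is the sum of $s^{\la^+}c_\la(F)$ over $\la\in\NN^n$. We show that $Z_{R,F}$ is a similar sum over $\ZZ^n$, and then express both sums through multiplication by one Laurent polynomial.

\begin{lemma}\label{lem:unfold}
Let $\delta=\dim S/R$. For real $a\geq0$ and $1/Q<s<1$, put $t=1/(sQ)$. Then, in $[0,\infty]$,
$$Z_{R,F}(s)=s^\delta\Big(\frac{1-t}{1-v}\Big)^g\sum_{\la\in\ZZ^n}s^{\la^+}t^{\la^-}c_\la(F).$$
\end{lemma}

\begin{proof}
Each $y_j$ generates $V_j$ over $\kk((x))$, because $\gcd(n_j,d_j)=1$. Its minimal polynomial determines $d_j/n_j$ and $b_j^{n_j}$, so these polynomials are distinct. Hence $1,y,\ldots,y^{n-1}$ is a basis of $V$ over $\kk((x))$, and of $R$ over $\kk[[x]]$.

Let $\theta:V\to\kk$ be the coefficient of $x^{-1}y^{n-1}$, and let $\La^\perp=\{\eta\in V\mid\theta(\eta\La)=0\}$. The coefficient of $y^{n-1}$ in $y^{i+j}$ is $0$ for $i+j<n-1$ and $1$ for $i+j=n-1$. Thus $\perp$ is a duality on lattices with $R^\perp=R$. It follows that an $R$-module $\La$ lies in $R$ if and only if $1\in\La^\perp$, and that $S^\perp$ is an ideal of codimension $2\delta$ in $S$.

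For $\La\in C_\la$, put $\rho(\La)=s^{\la^+-\la^--\delta}\varphi_F(\La,y\La)$. The exponent of $s$ is $\dim R/\La$ when $\La\subseteq R$. For $\eta\in V^\times$, let $|\eta|$ be the sum of the valuations of its $g$ components. Then $\rho(\eta\La)=s^{|\eta|}\rho(\La)$, and $\eta\in\La^\perp$ if and only if $1\in(\eta\La)^\perp$. Therefore
$$\sum_{\La:\ \eta\in\La^\perp}\rho(\La)=s^{-|\eta|}Z_{R,F}(s).$$
We average this identity over $\eta\in S^\perp$. Since $\La^\perp\cap S^\perp=(\La+S)^\perp$, the event $\eta\in\La^\perp$ has probability $Q^{-\la^-}$. So the left side becomes $s^{-\delta}\sum_\la s^{\la^+}t^{\la^-}c_\la(F)$. On the right side, $|\eta|-2\delta$ is a sum of $g$ independent variables, each equal to $m\geq0$ with probability $(1-v)v^m$. As $v/s=t$, the average of $s^{-|\eta|}$ is $s^{-2\delta}(1-v)^g(1-t)^{-g}$. The lemma follows.
\end{proof}

The next lemma rests on the simplest commutator relation in the skein algebra of the torus (compare Morton and Samuelson~\cite{MS}). It is essential that $\psi$ does not depend on $Q$.

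\begin{lemma}\label{lem:skein}
There are $\psi\in\ZZ[z_1^{\pm1},\ldots,z_n^{\pm1}]$ and $\delta'\in\ZZ$, depending only on the pairs $(n_j,d_j)$, such that for every orbit $\Omega\subset\ZZ^n$ of the symmetric group,
$$\sum_{\la\in\Omega}c_\la(F)=v^{-\delta'}(1-v)^{g-n}\sum_{\la\in\Omega}\langle\psi F\rangle_\la.$$
\end{lemma}

\begin{proof}
For $h$ in the Hecke algebra, let $\tr(h)$ be the sum over $\la\in\Omega$ of the coefficient of $[\la]$ in $hF(z)[\la]$. Each $\sigma_i$ commutes with $F(z)$ and preserves the span of every orbit. Hence $\tr$ is invariant under conjugation by the $\sigma_i$.

We draw braids on the cylinder $(\mathbb R/\ZZ)\times[0,1]$, the second coordinate being time. The endpoints are the same at times $0$ and $1$, and avoid the position $0$. Strands are numbered by their order in $(0,1)$. A strand passing through $0$ to the right gives a letter $\pi$, and a crossing in which the overstrand passes from the left to the right of the other gives a letter $\sigma_i$. The opposite events give the inverse letters.

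A \emph{layer} of type $(n',d')$ is a diagram without crossings, with $n'>0$ strands and total winding number $d'$. Given types $m_1,\ldots,m_k$ with $n$ strands in total, we superpose layers of these types, earlier layers passing over later ones. Let $\tr(m_1,\ldots,m_k)$ be the value of $\tr$ on the resulting braid.

This value depends only on the types. Indeed, two layers of the same type are joined by the linear interpolation of their lifts to $\mathbb R\times[0,1]$. During the interpolation the endpoints stay in $(0,1)$ and move identically at both ends. Different layers never collide, since they lie at different heights. So the braid changes only by conjugation by a word in the $\sigma_i^{\pm1}$.

\smallskip
\noindent\textbf{Claim:} If $m_1,\ldots,m_k$ are primitive vectors, then $\kappa^{n-k}\tr(m_1,\ldots,m_k)=\tr(\psi(Y))$ for an integer Laurent polynomial $\psi$ that depends only on the types. It is homogeneous, of degree equal to the total winding number.

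\smallskip
We use induction on $n-k$. If $k=n$ and $m_i=(1,r_i)$, the braid is $Y_1^{r_1}\cdots Y_n^{r_n}$, because $Y_i$ carries strand $i$ once around the cylinder, over the later strands and under the earlier ones. Otherwise some type $m$ has at least two strands. Write $m=m'+m''$, where $m'$ and $m''$ have positive first coordinates and $\det(m',m'')=1$. Draw layers of types $m'$ and $m''$ as straight lines in general position. They close up to geodesics of the torus, so they cross exactly once. Changing this crossing exchanges the two layers, and smoothing it gives a layer of type $m$. The relation $\sigma_i-\sigma_i^{-1}=\kappa$ yields
$$\tr(\ldots,m',m'',\ldots)-\tr(\ldots,m'',m',\ldots)=\pm\kappa\,\tr(\ldots,m,\ldots),$$
with a sign depending only on $m'$ and $m''$. This proves the claim.

\smallskip
Now draw $w^{-1}$ by joining the position of each $\xi_k$ to that of $\xi_{w^{-1}(k)}$ with a straight segment. The monomials of $V_j$ give a layer of type $(n_j,-d_j)$. Two lifted strands cross at most once, so the diagram is reduced, and $\ell(w)=\sum_{i<j}|n_id_j-n_jd_i|$. If we order the layers by decreasing $-d_j/n_j$, all crossings are positive, and the braid is $Q^{-\ell(w)/2}T_{w^{-1}}$. Let $\psi$ be given by the claim; it has degree $-d$. By Lemma~\ref{lem:average},
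$$\sum_{\la\in\Omega}c_\la(F)=Q^{-\ell(w)/2}\kappa^{g-n}\tr(\psi(Y))=Q^{\delta'}(1-v)^{g-n}\tr(\psi(z)),$$
where
$$\delta'=\frac{d(n-1)-n+g-\ell(w)}2=\sum_j\frac{(n_j-1)(d_j-1)}2+\sum_{i<j}\min(n_id_j,n_jd_i).$$
Finally $\tr(\psi(z))=\sum_{\la\in\Omega}\langle\psi F\rangle_\la$, since $[\la]$ is proportional to $E_\la$.
\end{proof}

\section{Comparison of the one-sided and two-sided traces}\label{sec:traces}

In this section $q$ and $t$ are formal variables. For $f\in\ZZ[a][z_1^{\pm1},\ldots,z_n^{\pm1}]$, we have $\langle f\rangle_\la\in\ZZ[a,v]$. We define two power series, using two different values of $v$:
$$\Tr_1(f)=\sum_{\la\in\NN^n}q^{\la^+}\langle f\rangle_\la\Big|_{v=t},\qquad \Tr_2(f)=\sum_{\la\in\ZZ^n}q^{\la^+}t^{\la^-}\langle f\rangle_\la\Big|_{v=qt}.$$
All fractions below are expanded in powers of $q$ and $t$, and $\CT$ denotes the constant term. We show that the two series agree up to a scalar.

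\begin{theorem}\label{thm:traces}
For every $f$, one has
$$(1-q)^n\Tr_1(f)=\frac{(1-q)^n(1-t)^n}{(1-qt)^n}\Tr_2(f)=\CT_z\bigg(f(z)\prod_{i<j}\frac{(1-z_i/z_j)(1-qtz_i/z_j)}{(1-qz_i/z_j)(1-tz_i/z_j)}\bigg).$$
\end{theorem}

The product on the right is the one in the knot invariants of Gorsky and Negu\c t~\cite{GN}. We obtain it from the diagonals of the two kernels
\begin{align*}
K_1(z,\ze)&=\prod_{i<j}\frac{(1-qtz_i/\ze_j)(1-\ze_i/\ze_j)}{1-t\ze_i/\ze_j}\ \prod_{i\le j}\frac1{1-qz_i/\ze_j},\\
K_2(z,\ze)&=(1-qt)^n\,\frac{\prod_{i<j}(1-qtz_i/z_j)(1-\ze_i/\ze_j)}{\prod_{i\le j}(1-qz_i/\ze_j)(1-t\ze_i/z_j)}.
\end{align*}
For $k=1,2$, let $(D_kf)(z)=\CT_\ze\big(K_k(z,\ze)f(\ze)\big)$. Part (a) of the next lemma is a form of the nonsymmetric Hall--Littlewood Cauchy identity of~\cite{BHMPS}. A symmetric analogue of part (b) appears in~\cite{GRRY}.

\begin{lemma}\label{lem:kernel}
Let $\la\in\ZZ^n$.
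\begin{itemize}
\item[(a)] For $v=t$, one has $D_1E_\la=q^{\la^+}E_\la$ if $\la\in\NN^n$, and $D_1E_\la=0$ otherwise.
\item[(b)] For $v=qt$, one has $D_2E_\la=q^{\la^+}t^{\la^-}E_\la$.
\end{itemize}
\end{lemma}

\begin{proof}
The stated eigenvalues are symmetric in $\la$. So it suffices to treat weakly decreasing $\la$, for which $E_\la=z^\la$, and to show that $D_k$ commutes with the operators~\eqref{eq:DL}.

Let $\la$ be weakly decreasing. We use induction on $n$. Suppose first that $\la_1\geq0$. Apart from the factor $1/(1-qz_1/\ze_1)$, the series $K_k\ze^\la$ contains only nonnegative powers of $\ze_1$. Its constant term in $\ze_1$ is therefore obtained by deleting that factor and putting $\ze_1=qz_1$. For both kernels, the factors involving $z_1$ then cancel, leaving $(qz_1)^{\la_1}$ times the same expression in the variables of index $2,\ldots,n$.

Suppose next that $\la_n<0$. Since $K_1$ contains no positive power of $\ze_n$, we have $D_1z^\la=0$. Apart from the factor $1/(1-t\ze_n/z_n)$, the series $K_2\ze^\la$ contains no positive power of $\ze_n$. So we delete that factor and put $\ze_n=z_n/t$. This leaves $(z_n/t)^{\la_n}$ times the same expression in the variables of index $1,\ldots,n-1$. One of the two cases always applies, which completes the induction.

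We turn to the commutation. Write $K_k=(\ze_i-\ze_{i+1})L$. The constant term is invariant under exchanging $\ze_i$ and $\ze_{i+1}$, so
$$\CT_\ze\big(K_k\cdot(\ze_{i+1}-v\ze_i)\,\partial_i^\ze f\big)=\CT_\ze\Big(f\cdot(\ze_i-\ze_{i+1})\,\partial_i^\ze\big((\ze_{i+1}-v\ze_i)L\big)\Big).$$
Thus it is enough to prove
\begin{equation}\label{eq:commute}
(z_{i+1}-vz_i)\,\partial_i^zL=\partial_i^\ze\big((\ze_{i+1}-v\ze_i)L\big).
\end{equation}
We rename the indices $i,i+1$ as $1,2$. We may discard from $L$ any factor that is symmetric both in $z_1,z_2$ and in $\ze_1,\ze_2$. In particular, we may discard the product of all factors involving another index.

For $K_1$ and $v=t$, what remains is $L=P/(\ze_2-v\ze_1)$ with $P=(\ze_2-qvz_1)(\ze_1-qz_2)$. We have $\partial^zP=q(\ze_2-v\ze_1)$ and $\partial^\ze P=q(z_2-vz_1)$. Both sides of~\eqref{eq:commute} are then $q(z_2-vz_1)$.

For $K_2$ and $v=qt$, what remains is $L=(z_2-vz_1)P$ with
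$$P=(\ze_1-qz_2)(z_1-t\ze_2)=z_1\ze_1+vz_2\ze_2-(qz_1z_2+t\ze_1\ze_2).$$
Now~\eqref{eq:commute} follows from
\[
\partial^z\big((z_2-vz_1)P\big)=(1+v)(qz_1z_2+t\ze_1\ze_2)-v(z_1+z_2)(\ze_1+\ze_2)=\partial^\ze\big((\ze_2-v\ze_1)P\big).\qedhere
\]
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:traces}]
Fix $k\in\{1,2\}$, and let $\epsilon_\la$ be the eigenvalue of $D_k$ on $E_\la$. Write $z^\mu=\sum_\la M_{\la\mu}E_\la$ and $fE_\la=\sum_\mu N_{\mu\la}z^\mu$, with coefficients in $\ZZ[a,q,t]$. For each $\la$, only finitely many $N_{\mu\la}$ are nonzero, and $\epsilon_\la$ tends to $0$ in the $(q,t)$-adic topology. So we may exchange the sums in
$$\Tr_k(f)=\sum_\la\epsilon_\la\sum_\mu M_{\la\mu}N_{\mu\la}=\sum_\mu\big(\text{coefficient of $z^\mu$ in }fD_kz^\mu\big)=\CT_z\big(f(z)K_k(z,z)\big).$$
Putting $\ze=z$ in $K_1$ and $K_2$ gives the theorem.
\end{proof}

\section{Proof of the Hilb-vs-Quot and ORS identities}\label{sec:main}

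In this section, we combine the previous results and return to the complex numbers.

\begin{theorem}\label{thm:HQ}
For every nondegenerate germ over $\CC$ and every composition $\nu$ of $d$, one has
$$\mathcal N_R(s,Q,a)=\mathcal N_S(s,sQ,a)\qquad\text{and}\qquad \mathcal F_{R,\nu}(s,Q)=\mathcal F_{S,\nu}(s,sQ).$$
\end{theorem}

\begin{proof}
We first count points over $\FF_Q$. By Lemma~\ref{lem:average} and~\eqref{eq:action}, the number $c_\la(F)$ is given by an element of $\ZZ[a,Q^{\pm1}]$ that depends only on $\la$, $F$ and the pairs $(n_j,d_j)$. Its coefficients in $a$ take integer values at arbitrarily large prime powers, so it lies in $\ZZ[a,Q]$. Hence
$$Z_{S,F}(s;Q)=\sum_{\la\in\NN^n}s^{\la^+}c_\la(F)$$
makes sense for any value of $Q$, and Lemma~\ref{lem:skein} holds identically in $v$. By~\eqref{eq:action} again, only finitely many distinct polynomials occur among the $c_\la(F)$ and the $\langle\psi F\rangle_\la$. So all the series below converge absolutely for $0<q,t<1$.

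Let $a\geq0$ and $1/Q<s<1$. Put $q=s$ and $t=1/(sQ)$, so that $qt=1/Q$. Lemma~\ref{lem:skein} at $v=t$ gives
$$Z_{S,F}(s;sQ)=t^{-\delta'}(1-t)^{g-n}\Tr_1(\psi F).$$
Lemmas~\ref{lem:unfold} and~\ref{lem:skein} at $v=qt$ give
$$Z_{R,F}(s)=q^{\delta-\delta'}\,t^{-\delta'}(1-t)^g(1-qt)^{-n}\Tr_2(\psi F).$$
By Theorem~\ref{thm:traces}, we have $(1-qt)^{-n}\Tr_2=(1-t)^{-n}\Tr_1$. Therefore
$$Z_{R,F}(s)=s^{\delta-\delta'}Z_{S,F}(s;sQ).$$
Both $Z_{R,F}(s)$ and $Z_{S,F}(s;sQ)$ are power series in $s$ converging for $|s|<1$, so this identity holds coefficientwise. For $F=h_d$ both have constant term $1$, whence $\delta=\delta'$. We conclude that the numbers of $\FF_Q$-points of $\Nest_A^{l,r}$ and $\Flag_A^{l,\nu}$ are polynomials in $Q$, that they depend on the germ only through the pairs $(n_j,d_j)$, and that they satisfy~\eqref{eq:HQ}.

Now let $\kk=\CC$. Since $R$ contains $x^NS$ for some $N$, truncating the $y_j$ at a high order leaves $R$ unchanged and multiplies $y$ by a unit of $R$. So we may assume that the $y_j$ are polynomials. Let $B\subset\CC$ be the ring generated by their coefficients and by the inverses of the elements $b_j$ and $b_i^{n_i}-b_j^{n_j}$ that Definition~\ref{def:germ} requires to be nonzero. Put $S_B=\prod_jB[[\varpi_j]]$, and let $R_B$ be the quotient of $B[[x]][y]$ by the characteristic polynomial of $y$ on $S_B$. The varieties in question are then defined over $B$. At every homomorphism $B\to\FF_Q$, they specialize to the varieties of a nondegenerate germ with the same pairs $(n_j,d_j)$.

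By a theorem of Katz~\cite{Katz}, if a complex variety has a model over a finitely generated ring whose fibers over all finite fields $\FF_Q$ have $P(Q)$ points, for a fixed polynomial $P$, then its weight polynomial is $P(Q)$. This completes the proof.
\end{proof}

\begin{theorem}\label{thm:ORS}
For all $n,d\geq1$, the germ $y^n=x^d$ satisfies the ORS conjecture:
$$\mathcal N_R(s,Q,a)=\mathcal P_{n,d}\big(s,(sQ)^{-1},a\big).$$
The same holds for every nondegenerate germ over $\CC$ whose slopes are all equal.
\end{theorem}

\begin{proof}
By Theorem~\ref{thm:quot} and Katz's theorem, $\mathcal N_S(s,Q,a)=\mathcal P_{n,d}(s,1/Q,a)$. Replace $Q$ by $sQ$ and apply Theorem~\ref{thm:HQ}.
\end{proof}

\begin{remark}
For germs with several slopes, Theorem~\ref{thm:HQ} shows that the ORS conjecture is equivalent to its version for submodules of $S$. We do not prove either version for those germs, and we make no claim about branches with more than one Puiseux pair.
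\end{remark}

\begin{example}
Let $n=2$ and $d=3$. The invariant subsets of $\NN$ are the translates of $\NN$ and of $\NN\setminus\{1\}$. For $\De=\NN$, the times $0$ and $1$ are rises, so $\wt(\De)=(1+a)(1+aQ)$. For $\De=\NN\setminus\{1\}$, the only rise is $0$ and the list has length one at time $1$, so $\wt(\De)=Q(1+a)$. Hence
$$\mathcal N_S=\frac{1+a}{1-s}\,(1+sQ+aQ),\qquad \mathcal N_R=\frac{1+a}{1-s}\,(1+s^2Q+asQ).$$
In the variables of~\cite{ORS}, the last factor is $1+\mathsf q^4\mathsf t^2+\mathsf a^2\mathsf q^2\mathsf t^3$. Up to a monomial, this is the Poincar\'e polynomial of the reduced homology of the trefoil.
\end{example}

\end{document}
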